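\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}

\title[Alexandrov's conjecture for centrally symmetric surfaces]
{Alexandrov's area--diameter conjecture\\ for centrally symmetric convex surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A.~D.~Alexandrov conjectured that a closed convex surface of area $A$ and intrinsic diameter $D$ satisfies $A\le\frac\pi2D^2$, with equality only for the doubly covered disk. We prove the conjecture, including the equality case, for all centrally symmetric convex surfaces. As a consequence we obtain a sharp reverse form of Pu's inequality for nonnegatively curved projective planes. The proof combines the Lorentzian signature of the area form of flat cone spheres with a new sharp inequality for matrices with entries in $[-1,1]$.
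\end{abstract}

\maketitle

\section{Introduction}

A \emph{closed convex surface} is the boundary of a convex body in $\R^3$, or a doubly covered plane convex domain, with its intrinsic metric $d$. Let $A$ be its area and $D$ its diameter. Alexandrov \cite{A} conjectured that
\[
A\le\frac\pi2\,D^2,
\]
with equality only for the doubly covered disk.

\subsection*{Previous results}
Bishop's inequality gives $A/D^2\le\pi$. After work of Sakai \cite{Sa} and Shioya \cite{Sh1}, and the bound $8/\pi\approx2.546$ of Calabi and Cao \cite{CC}, Shioya \cite{Sh2} obtained $A/D^2<2.486$. The best known bound is $2\pi/3\approx2.094$, due to Stehl\'\i k \cite{St}. To our knowledge, no better bound was known for centrally symmetric surfaces.

The conjectured bound $\pi/2\approx1.571$ was known for some special families; see \cite{FK} for references. These are doubly covered domains, surfaces of revolution (Makuha; Abreu and Freitas), tetrahedra (Makai \cite{Ma}; Zalgaller \cite{Za}), and rectangular boxes (Nikonorov and Nikonorova). Freitas and Krej\v ci\v r\'\i k \cite{FK} proved it when some point has a one-point cut locus, which covers ellipsoids.

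\subsection*{New results}
We settle the centrally symmetric case, with no regularity assumption. On a doubly covered domain, $x\mapsto-x$ is understood to exchange the sheets.

\begin{thm}\label{main}
Let $\Sigma$ be a closed convex surface that is symmetric about the origin, and let $L=\max_{x\in\Sigma}d(x,-x)$. Then
\[
A\le\frac\pi2L^2\le\frac\pi2D^2 .
\]
Moreover, $A=\frac\pi2L^2$ if and only if $\Sigma$ is isometric to a doubly covered disk.
\end{thm}

For a polytope the proof gives more: some pair of opposite \emph{vertices} is at distance at least $\sqrt{2A/\pi}$.

For a metric on $\R P^2$, let $\ell(x)$ be the length of a shortest noncontractible loop based at $x$. Pu's inequality \cite{Pu} says that $\Area\ge\frac2\pi\min\ell^2$. Theorem \ref{main} gives a sharp bound in the opposite direction.

\begin{cor}\label{pu}
Every Riemannian metric of nonnegative curvature on $\R P^2$ satisfies
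\[
\Area<\frac\pi4\max\ell^2,
\]
and the constant is optimal. In particular, Alexandrov's inequality holds for every nonnegatively curved Riemannian two-sphere with a fixed-point-free isometric involution.
\end{cor}

There are also consequences for bodies without symmetry.

\begin{cor}\label{gen}
Let $B\subset\R^3$ be a convex body whose boundary has area $A$ and intrinsic diameter $D$.
\begin{enumerate}
\item[(a)] There is a line such that the orthogonal projection of $B$ to every plane containing that line has perimeter at least $\sqrt{8A/\pi}$. The constant is optimal.
\item[(b)] If $-B$ is contained in a translate of $tB$, where $t\ge1$, then $A\le\frac\pi8(1+t)^2D^2$.
\end{enumerate}
\end{cor}

Part (b) improves on $2\pi/3$ when $t<4/\sqrt3-1\approx1.309$. We do not prove the conjecture for arbitrary convex surfaces, and for those Stehl\'\i k's bound remains the best.

\subsection*{Method}
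On a symmetric polytope, a shortest path between opposite vertices and its antipodal image form a closed curve that bisects the curvature. Imagine inserting thin strips along all these curves, keeping the cone angles fixed. The first variation of area is bounded by the lengths of the curves. The second variation is a quadratic form which, by Gauss--Bonnet, depends only on the vertex curvatures and on which side of each curve each vertex lies. A reverse Cauchy--Schwarz inequality bounds the area in terms of these two variations. It remains to bound the quadratic form from below, and this can be done sharply for every matrix of signs.

\subsection*{Standard facts}
We use the following properties of convex surfaces and their curvature measures $\omega$; see \cite{A,Po,Sc}.
\begin{enumerate}
\item[(F1)] Shortest paths do not branch. The total angle at an interior point of a shortest path is $2\pi$.
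\item[(F2)] If shortest paths $qy$ and $qz$ of lengths $r,s$ make an angle $\theta$ at $q$, then $d(y,z)^2\le r^2+s^2-2rs\cos\theta$.
\item[(F3)] If a disk $P$ is bounded by finitely many shortest arcs and has interior angles $\alpha_k$, then $\omega(\inte P)+\sum(\pi-\alpha_k)=2\pi$. The total curvature of the surface is $4\pi$.
\item[(F4)] If convex bodies converge to a body with interior points, then the areas and intrinsic distances of their boundaries converge, and the curvature measures converge weakly.
\end{enumerate}
Throughout, $\kappa=2/\pi$.

\section{A matrix inequality}\label{matrix}

Let $p_1,\dots,p_n>0$ have sum $1$, and let $S$ be any $n\times n$ matrix with entries in $[-1,1]$. Put
\[
T_{ij}=\frac\pi2\sum_k p_kS_{ik}S_{jk}\in\Bigl[-\frac\pi2,\frac\pi2\Bigr].
\]
For $a,b\in\R^n$ define
\begin{equation}\label{Q}
Q(a,b)=\sum_{i,j}\Bigl[(a_ia_j-S_{ij}S_{ji}b_ib_j)\cos T_{ij}+2S_{ji}b_ia_j\sin T_{ij}\Bigr]-\kappa\sum_i\frac{b_i^2}{p_i}.
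\end{equation}

\begin{prop}\label{mat}
There are $a,b\in\R^n$, with $a_i>0$ and $\sum a_i=1$, such that
\[
Q(a,b)\ge\kappa W,\qquad\text{where } W=\sum_i\frac{a_i^2+b_i^2}{a_i}.
\]
\end{prop}

\begin{proof}
\emph{Step 1: the choice of $a$.}
The matrix with entries $p_i(\kappa+\cos T_{ij})$ is positive. Let $a$ be its Perron eigenvector, normalized by $\sum a_i=1$, and let $\lambda$ be the eigenvalue. Put
\[
U_i=\sum_ja_j\cos T_{ij},\qquad \xi_i=\sum_ja_jS_{ji}\sin T_{ij},\qquad J=\sum_ia_iU_i .
\]
The eigenvalue equation is
\begin{equation}\label{perron}
\lambda a_i=p_i(\kappa+U_i).
\end{equation}
Summing gives $\sum p_iU_i=\lambda-\kappa$, so $\kappa\le\lambda\le\kappa+1$. Multiplying \eqref{perron} by $U_i$ and summing gives
\begin{equation}\label{U2}
\sum_ip_iU_i^2=\lambda J-\kappa(\lambda-\kappa).
\end{equation}

\emph{Step 2: a lower bound for $\sum p_k(U_k^2+\xi_k^2)$.}
A \emph{signed index} is a pair $(j,\eps)$ with $\eps=\pm1$. For two signed indices put
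\[
\rho=\frac\pi2-\eps\eps'T_{jj'}\in[0,\pi].
\]
Since $|x-y|\le1-xy$ for $x,y\in[-1,1]$, we have for every $i$
\begin{equation}\label{bell}
|\eps T_{ij}-\eps'T_{ij'}|\le\frac\pi2\sum_lp_l\,|\eps S_{jl}-\eps'S_{j'l}|\le\rho .
\end{equation}
(This is Bell's inequality \cite{Be}.)

Fix $k$. Choose a random signed index by taking $j$ with probability $a_j$, and then $\eps$ with conditional mean $S_{jk}$. Let $(j',\eps')$ be an independent copy, and write $\E_k$ for expectation. Put
\[
\phi=\eps T_{kj},\qquad\phi'=\eps'T_{kj'}.
\]
Then $\E_k\cos\phi=U_k$ and $\E_k\sin\phi=\xi_k$, so
\[
\E_k\cos(\phi-\phi')=U_k^2+\xi_k^2 .
\]

The function $f(r)=\sin r-r\cos r$ is strictly increasing on $[0,\pi]$, because $f'(r)=r\sin r$. Direct integration gives, for $r=|\phi-\phi'|\le\pi$,
\[
\int_0^\pi|\sin(s-\phi)|\,|\sin(s-\phi')|\,ds=\frac\pi2\cos r+f(r).
\]
Let $h_k(s)=\E_k|\sin(s-\phi)|$. Its mean over $[0,\pi]$ is $\kappa$. Multiplying the last identity by $\kappa$ and taking expectations, we get
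\[
U_k^2+\xi_k^2+\kappa\,\E_kf(|\phi-\phi'|)=\kappa\int_0^\pi h_k^2\,ds=2\kappa^2+\kappa\int_0^\pi(h_k-\kappa)^2ds .
\]
Therefore
\begin{equation}\label{pointwise}
U_k^2+\xi_k^2+\kappa\,\E_kf(\rho)=2\kappa^2+\Delta_k,
\end{equation}
where
\begin{equation}\label{defect}
\Delta_k=\kappa\int_0^\pi(h_k-\kappa)^2ds+\kappa\,\E_k\bigl[f(\rho)-f(|\phi-\phi'|)\bigr].
\end{equation}
Both terms of $\Delta_k$ are nonnegative, the second by \eqref{bell}.

Now average over $k$. We have
\[
f(\rho)=\cos T_{jj'}+\Bigl(T_{jj'}-\frac\pi2\eps\eps'\Bigr)\sin T_{jj'} .
\]
Given $j$ and $j'$, the mean of $\eps\eps'$ is $S_{jk}S_{j'k}$. By the definition of $T_{jj'}$, the second term disappears when we sum over $k$ with weights $p_k$. Hence $\sum_kp_k\E_kf(\rho)=J$. With $\Delta=\sum p_k\Delta_k\ge0$, equation \eqref{pointwise} gives
\[
\sum_kp_k(U_k^2+\xi_k^2)+\kappa J=2\kappa^2+\Delta .
\]
Together with \eqref{U2}, this yields
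\begin{equation}\label{xi}
\sum_kp_k\xi_k^2=(\kappa+\lambda)(\kappa-J)+\Delta .
\end{equation}

\emph{Step 3: the choice of $b$.}
Let $b_i=p_i\xi_i/(\kappa+\lambda)$. Since $\cos T_{ij}\ge0$ and $2|b_ib_j|\le b_i^2a_j/a_i+b_j^2a_i/a_j$,
\[
\sum_{i,j}S_{ij}S_{ji}b_ib_j\cos T_{ij}\le\sum_i\frac{U_i}{a_i}\,b_i^2 .
\]
Using \eqref{perron} and then \eqref{xi}, we obtain
\begin{equation}\label{gain}
\begin{aligned}
Q(a,b)-\kappa W&\ge J-\kappa+2\sum_ib_i\xi_i-\sum_i\Bigl(\frac{U_i+\kappa}{a_i}+\frac\kappa{p_i}\Bigr)b_i^2\\
&=J-\kappa+\frac1{\kappa+\lambda}\sum_ip_i\xi_i^2=\frac\Delta{\kappa+\lambda}\ \ge\ 0 .
\end{aligned}
\end{equation}
This proves the proposition.
\end{proof}

For the equality case we record two further bounds. We have $a_i\ge\kappa p_i/\lambda$ and $\kappa(\kappa+\lambda)^2\ge4\kappa^2\lambda\ge\lambda$. With Cauchy--Schwarz, these give
\begin{equation}\label{W}
\Bigl(\sum_i|b_i|\Bigr)^2\le W-1\le\sum_ip_i\xi_i^2\le1 .
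\end{equation}

\section{A reverse Cauchy--Schwarz inequality}

In this section $\Sigma$ is the oriented boundary of any convex polytope, and $\Sigma^\circ$ is the complement of its vertices. On $\Sigma^\circ$ we use local Euclidean coordinates $z$, defined up to $z\mapsto e^{\ii\theta}z+\text{const}$. Tangent vectors are written as complex numbers, and $u\times v=\operatorname{Im}(\bar uv)$.

A one-form with values in the tangent bundle is locally
\[
\eta=\eta^1+\ii\eta^2=P\,dz+R\,d\bar z .
\]
The condition $d\eta=0$, the function $P$, and the two-form $\eta^1\wedge\eta^2=(|P|^2-|R|^2)\,dA$ do not depend on the coordinate.

The next lemma expresses the known fact that the area form on flat cone spheres with fixed positive curvatures has exactly one positive direction (Thurston \cite{Th}; see also Deligne and Mostow \cite{DM}). We include a proof.

\begin{lem}\label{hodge}
If $\eta$ is smooth, closed and compactly supported in $\Sigma^\circ$, then
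\[
A\int_\Sigma\eta^1\wedge\eta^2\le\Bigl|\int_\Sigma P\,dA\Bigr|^2 .
\]
\end{lem}

\begin{proof}
Near a vertex of curvature $\omega$, placed at $z=0$, a conformal coordinate is $w=z^\nu$, where $\nu=2\pi/(2\pi-\omega)>1$. This makes $\Sigma$ a compact Riemann surface on which $dA$ has a density in $L^p$ for some $p>1$. Let $P_0$ be the mean value of $P$. The Poisson equation $F_{z\bar z}=P-P_0$ then has a continuous solution $F\colon\Sigma\to\mathbb C$, smooth on $\Sigma^\circ$.

The expression $s=F_{\bar z}$ defines a vector field on $\Sigma^\circ$. Near a vertex, $F+P_0|z|^2$ is bounded and harmonic, hence smooth in $w$. So $|s|=O(|z|^\mu)$ and $|ds|=O(|z|^{\mu-1})$, where $\mu=\min(1,\nu-1)>0$.

Put $\tilde\eta=\eta-ds$. Its $dz$-coefficient is the constant $P_0$, so
\[
\int\tilde\eta^1\wedge\tilde\eta^2\le A|P_0|^2 .
\]
On the other hand,
\[
\tilde\eta^1\wedge\tilde\eta^2-\eta^1\wedge\eta^2=d\bigl(\tfrac12\,s\times ds-s\times\eta\bigr).
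\]
Apply Stokes' theorem outside the disks of radius $r$ about the vertices. The boundary terms are $O(r^{2\mu})$, so $\int\tilde\eta^1\wedge\tilde\eta^2=\int\eta^1\wedge\eta^2$.
\end{proof}

We apply this to forms concentrated near geodesics. Consider finitely many simple geodesic arcs $e$, of lengths $\ell_e$, each joining two distinct vertices and containing no other vertex. Assume that their interiors meet transversally, and that exactly two arcs leave each vertex, in different directions. Give each arc a unit normal $n_e$ and a parallel vector field $v_e$.

To a crossing of $e$ and $e'$ assign the number
\begin{equation}\label{cross}
\sgn(n_e\times n_{e'})\;v_e\times v_{e'} .
\end{equation}
At a vertex of curvature $\omega$, cut a small disk along a radius that lies on neither arc, and unfold it to a plane sector of angle $2\pi-\omega$. Going counterclockwise we meet an arc $e_1$ and then an arc $e_2$. Let $w_k=v_{e_k}$ if $n_{e_k}$ points counterclockwise, and $w_k=-v_{e_k}$ otherwise. Assign to the vertex the number
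\begin{equation}\label{vertex}
\tfrac12\,w_1\times w_2-\tfrac14\,|w_1+w_2|^2\cot\frac\omega2 .
\end{equation}
Let $I$ be the sum of these numbers over all crossings of unordered pairs of arcs and over all vertices.

\begin{lem}\label{arcs}
$A\,I\le\bigl(\frac12\sum_e|v_e|\ell_e\bigr)^2$.
\end{lem}

\begin{proof}
Near $e$ take Euclidean coordinates $(x,y)$ with $e=[0,\ell_e]\times\{0\}$ and $n_e=\partial_y$. Let $\chi$ be a smooth nondecreasing function that equals $0$ on $(-\infty,-1]$ and $1$ on $[1,\infty)$. Let $g$ be a smooth function on $[0,\ell_e]$ that is positive in the interior, vanishes at both ends, is linear near them, and is small in $C^1$. Put $\chi_e=\chi(y/g(x))$ and extend $d\chi_e$ by zero. Then
\[
\eta_0=\sum_ev_e\,d\chi_e
\]
is a smooth closed form on $\Sigma^\circ$. We have
\[
\iint\partial_y\chi_e=\ell_e,\qquad\iint\partial_x\chi_e=-\int g'(x)\,dx\int u\chi'(u)\,du=0 .
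\]
So the $dz$-coefficient of $\eta_0$ has integral of modulus at most $\frac12\sum|v_e|\ell_e$.

Remove small disks about the vertices. On the rest of $\Sigma$,
\[
\eta_0^1\wedge\eta_0^2=\sum_{\{e,e'\}}(v_e\times v_{e'})\,d\chi_e\wedge d\chi_{e'} .
\]
Near a crossing, $d\chi_e\wedge d\chi_{e'}$ has integral $\sgn(n_e\times n_{e'})$. This part of $\Sigma$ therefore contributes the sum of the numbers \eqref{cross}.

On the unfolded disk about a vertex, $\eta_0=d\sigma$. Here $\sigma$ depends only on the polar angle, and runs along the broken line
\[
\sigma_0,\quad\sigma_0+w_1,\quad\sigma_0+w_1+w_2 .
\]
Choose $\sigma_0=(w_1+w_2)/(e^{-\ii\omega}-1)$. The last value is then $e^{\ii(2\pi-\omega)}\sigma_0$, so $\sigma$ is a well-defined bounded vector field on the punctured disk.

In each disk replace $\eta_0$ by $d(\zeta\sigma)$, where the smooth function $\zeta$ is $0$ near the vertex and $1$ near the boundary circle. We obtain a closed form $\eta$ with compact support in $\Sigma^\circ$. Since $\sigma$ is bounded, the divergence theorem shows that the integral of the $dz$-coefficient is unchanged. By Stokes' theorem, the disk contributes to $\int\eta^1\wedge\eta^2$ the amount
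\[
\tfrac12\oint\sigma\times d\sigma=\tfrac12w_1\times w_2+\tfrac12\sigma_0\times(w_1+w_2)=\tfrac12w_1\times w_2-\tfrac12|\sigma_0|^2\sin\omega .
\]
This equals \eqref{vertex}, because $|\sigma_0|=|w_1+w_2|/(2\sin\frac\omega2)$. Thus $\int\eta^1\wedge\eta^2=I$, and Lemma \ref{hodge} applies.
\end{proof}

\section{Proof of the inequality}\label{ineq}

Let $\Sigma$ bound a centrally symmetric polytope with vertices $\pm x_1,\dots,\pm x_n$. Let $\omega_i$ be the curvature at $x_i$, and put
\[
p_i=\frac{\omega_i}{2\pi},\qquad\ell_i=d(x_i,-x_i).
\]
Then $\sum p_i=1$.

Choose a shortest path $\gamma_i$ from $x_i$ to $-x_i$. By (F1) it contains no other vertex. It differs from $-\gamma_i$, since otherwise its midpoint would be fixed by $x\mapsto-x$. By (F1), $c_i=\gamma_i\cup(-\gamma_i)$ is therefore a simple closed curve. The antipodal map exchanges the two closed disks bounded by $c_i$, by Brouwer's fixed point theorem. Call them $H_i$ and $-H_i$.

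Define $S_{ii}=0$, and for $k\ne i$ define $S_{ik}\in\{\pm1\}$ by the condition
\[
S_{ik}\,x_k\in H_i .
\]
Let $T$ and $Q$ be built from $p$ and $S$ as in Section \ref{matrix}.

\begin{prop}\label{geom}
For all $a,b\in\R^n$,
\[
A\,Q(a,b)\le\Bigl(\sum_i\ell_i\sqrt{a_i^2+b_i^2}\Bigr)^2 .
\]
\end{prop}

\begin{proof}
\emph{Intersections.} Let $i\ne j$. The path $\gamma_i$ meets each of $\pm\gamma_j$ at most once, and transversally. Otherwise the two shortest paths would overlap by (F1), and one would contain an endpoint of the other. Since $\gamma_i$ joins the two sides of $c_j$, it crosses $c_j$ exactly once. Hence $c_i\cap c_j$ is one antipodal pair.

It follows that $H_i\cap H_j$ is a disk, bounded by an arc of $c_i$ through $S_{ji}x_i$ and an arc of $c_j$ through $S_{ij}x_j$. Its angles at the two crossing points are equal, because the antipodal map sends each to the vertical angle of the other. Write these angles as $\pi-\theta_{ij}$, with $0<\theta_{ij}<\pi$.

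By symmetry, the angles of $H_i$ at $x_i$ and $-x_i$ add up to $2\pi-\omega_i$. So there is a number $\delta_i$ such that the angle of $H_i$ at $\eps x_i$ is
\[
\pi-\frac{\omega_i}2-2\eps\delta_i\qquad(\eps=\pm1).
\]
For $k\ne i,j$, the disk $H_i\cap H_j$ contains one of $\pm x_k$ if $S_{ik}=S_{jk}$, and neither otherwise. Thus (F3) gives
\[
\sum_k\omega_k\frac{1+S_{ik}S_{jk}}2+2S_{ji}\delta_i+2S_{ij}\delta_j+2\theta_{ij}=2\pi .
\]
The terms $k=i,j$ in this sum account for the parts $\omega_i/2$ and $\omega_j/2$ of the exterior angles. The sum equals $\pi+2T_{ij}$, so
\begin{equation}\label{theta}
\theta_{ij}=\frac\pi2-T_{ij}-S_{ji}\delta_i-S_{ij}\delta_j .
\end{equation}

\emph{The vectors.} Write $a_i+\ii b_i=r_ie^{\ii\beta_i}$ with $r_i\ge0$, and put $\psi_i=-\beta_i-\delta_i$. Orient $c_i$ as the boundary of $H_i$, and let $n_i$ be the unit normal pointing into $H_i$. On the half of $c_i$ that starts at $\eps x_i$, take the parallel vector field $r_ie^{\ii\eps\psi_i}n_i$. Lemma \ref{arcs}, applied to these $2n$ arcs, gives
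\[
A\,I\le\Bigl(\sum_ir_i\ell_i\Bigr)^2 .
\]
It remains to show that $I\ge Q(a,b)$.

\emph{Crossings.} Consider the crossing at which the oriented boundary of $H_i\cap H_j$ passes from $c_i$ to $c_j$. Each crossing corresponds in this way to exactly one ordered pair $(i,j)$. There $n_j=e^{\ii\theta_{ij}}n_i$. The crossing lies on the half of $c_i$ that starts at $S_{ji}x_i$, and on the half of $c_j$ that starts at $-S_{ij}x_j$. By \eqref{theta}, the number \eqref{cross} is
\begin{align*}
r_ir_j\sin(\theta_{ij}&-S_{ji}\psi_i-S_{ij}\psi_j)=r_ir_j\cos(T_{ij}-S_{ji}\beta_i-S_{ij}\beta_j)\\
&=(a_ia_j-S_{ij}S_{ji}b_ib_j)\cos T_{ij}+(S_{ji}b_ia_j+S_{ij}b_ja_i)\sin T_{ij}.
\end{align*}
The sum over ordered pairs is exactly the off-diagonal part of \eqref{Q}.

\emph{Vertices.} At $\eps x_i$, unfold so that the outgoing arc comes first and points in direction $1$. The incoming arc then lies on the ray in direction $e^{\ii\alpha}$, where $\alpha=\pi-\omega_i/2-2\eps\delta_i$. The inward normals of the two arcs are $\ii$ and $-\ii e^{\ii\alpha}$. Hence
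\[
w_1=\ii r_ie^{\ii\eps\psi_i},\qquad w_2=\ii r_ie^{\ii(\alpha-\eps\psi_i)}=w_1e^{\ii\varphi},\qquad\varphi=\pi-\frac{\omega_i}2+2\eps\beta_i .
\]
The number \eqref{vertex} is
\[
\frac{r_i^2}2\Bigl(\sin\varphi-(1+\cos\varphi)\cot\frac{\omega_i}2\Bigr)=\frac{r_i^2}2\cdot\frac{\cos2\beta_i-\cos(\omega_i/2)}{\sin(\omega_i/2)} .
\]
So the two vertices $\pm x_i$ together contribute
\[
a_i^2\tan\frac{\omega_i}4-b_i^2\cot\frac{\omega_i}4\ \ge\ a_i^2\sin\frac{\omega_i}4-\frac4{\omega_i}b_i^2=a_i^2\cos T_{ii}-\kappa\frac{b_i^2}{p_i},
\]
where we used $T_{ii}=\frac\pi2(1-p_i)$. The right side is the $i$th diagonal term of \eqref{Q}.
\end{proof}

\begin{proof}[Proof of the inequality in Theorem \ref{main}]
For a polytope, take $a,b$ from Proposition \ref{mat}. Proposition \ref{geom} and Cauchy--Schwarz give
\begin{equation}\label{chain}
\kappa A\,W\le A\,Q(a,b)\le\Bigl(\sum_ir_i\ell_i\Bigr)^2\le W\sum_ia_i\ell_i^2 .
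\end{equation}
Hence
\[
A\le\frac\pi2\sum_ia_i\ell_i^2\le\frac\pi2\max_i\ell_i^2\le\frac\pi2L^2 .
\]
A symmetric body with interior points is a limit of symmetric polytopes, and both $A$ and $L$ pass to the limit by (F4).

If $\Sigma$ doubly covers a plane domain, then $2|x|\le d(x,-x)\le L$ for all $x$. The domain lies in a disk of radius $L/2$, so $A\le\frac\pi2L^2$, with equality only if it is that disk.
\end{proof}

\section{The equality case}

The doubly covered disk of radius $r$ has $A=2\pi r^2$ and $D=2r$. So equality holds throughout Theorem \ref{main} for any symmetric surface isometric to it.

Conversely, suppose that $\kappa A=L^2$. Doubly covered domains were treated above, so let $\Sigma=\partial B$, where $B$ has interior points. Choose symmetric polytopes $B_m\to B$ such that every point of $\Sigma$ is a limit of vertices. For example, approximate $B$ by strictly convex symmetric bodies, and take convex hulls of fine symmetric nets on their boundaries.

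Apply Sections \ref{matrix} and \ref{ineq} to $\partial B_m$, whose invariants we call $A_m$ and $L_m$. We omit $m$ from the other notation and pass to subsequences when needed. All limits are taken as $m\to\infty$.

\subsection*{Step 1: the defect vanishes}
By \eqref{chain} and \eqref{W},
\[
0\le Q(a,b)-\kappa W\le2\,(L_m^2/A_m-\kappa)\to0 .
\]
So $\Delta\to0$ by \eqref{gain}.

All Fourier coefficients of $|\sin|$ on $\R/\pi\mathbb Z$ are nonzero. Hence the uniform distribution is the only probability measure on $[-\frac\pi2,\frac\pi2]$ whose convolution with $|\sin|$ is constant. By \eqref{defect} and weak compactness, if $\Delta_k$ is small, then the law of $\phi$ is close to uniform and $\xi_k=\E_k\sin\phi$ is small. Since $\sum p_k\Delta_k\to0$, it follows that $\sum p_k\xi_k^2\to0$. By \eqref{W},
\begin{equation}\label{small}
\sum_i|b_i|\to0,\qquad\sum_ir_i\to1,\qquad Q(a,b)\to\kappa .
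\end{equation}

Fix $k=k(m)$ with $\Delta_k\to0$, and from now on use the random signed indices attached to this $k$. Since $f$ is continuous and strictly increasing, \eqref{defect} gives
\begin{equation}\label{circle}
\phi\to\text{uniform on }[-\tfrac\pi2,\tfrac\pi2]\text{ in law},\qquad\rho-|\phi-\phi'|\to0\text{ in probability}.
\end{equation}

\subsection*{Step 2: $d(y,-y)=L$ for every $y\in\Sigma$}
Choose $i=i(m)$ so that a suitable choice of $\pm x_i$ tends to $y$. Put $g=\eps T_{ij}$ and $g'=\eps'T_{ij'}$, so that $U_i=\E_k\cos g$. Applying \eqref{bell} with $\eps'$ and with $-\eps'$ gives
\[
|g-g'|\le\rho,\qquad|g+g'|\le\pi-\rho .
\]
Take a limit of the laws of $(\phi,g)$. By \eqref{circle}, any two points $(s,t)$ and $(s',t')$ of its support satisfy
\[
|t-t'|\le|s-s'|,\qquad|t+t'|\le\pi-|s-s'| .
\]
The support is therefore the graph of a $1$-Lipschitz function $G$ on $[-\frac\pi2,\frac\pi2]$ with $G(\frac\pi2)=-G(-\frac\pi2)$. This function has a zero $s_0$, and
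\[
|G(s)|\le\min\bigl(|s-s_0|,\ \pi-|s-s_0|\bigr).
\]
Hence $\lim U_i\ge\frac1\pi\int_{-\pi/2}^{\pi/2}\cos s\,ds=\kappa$.

Now increase $a_i$ by $\tau>0$ and apply Proposition \ref{geom}:
\[
A_m\Bigl(Q(a,b)+2\tau U_i-2\tau\sum_j|b_j|\Bigr)\le\Bigl(L_m\sum_jr_j+\tau\ell_i\Bigr)^2 .
\]
By \eqref{small}, the limit gives $L^2(1+2\tau)\le(L+\tau\,d(y,-y))^2$. Letting $\tau\to0$ shows that $d(y,-y)\ge L$.

\subsection*{Step 3: equators and lunes}
Call $\gamma\cup(-\gamma)$ an \emph{equator} if $\gamma$ is a shortest path between antipodal points of $\Sigma$. Each arc of length $L$ of an equator joins antipodal points, so it is a shortest path by Step 2. An equator is thus a simple closed geodesic. It bounds two closed disks $\pm H$, which we call \emph{hemispheres}.

Two distinct equators $\partial H$ and $\partial H'$ must meet, and by (F1) they meet in exactly one antipodal pair $\pm q$. The \emph{lune} $H\cap(-H')$ is bounded by two shortest paths from $q$ to $-q$. As in Section \ref{ineq}, it has the same angle $\alpha=\alpha(H,H')\in(0,\pi)$ at both tips. Set also $\alpha(H,H)=0$ and $\alpha(H,-H)=\pi$. In all cases, using (F3),
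\begin{equation}\label{lunecurv}
\omega\bigl((\inte H)\setminus H'\bigr)=2\alpha(H,H'),\qquad\alpha(H,H')+\alpha(H,-H')=\pi .
\end{equation}

Let $y$ be an interior point of the lune with $r=d(q,y)\le d(-q,y)$. By (F1), a shortest path from $q$ to $y$ stays in the lune. It makes an angle at most $\alpha/2$ with one of the sides. Then (F2) gives $r^2\le L^2+r^2-2Lr\cos\frac\alpha2$, that is,
\begin{equation}\label{radius}
r\le\frac L{2\cos(\alpha/2)} .
\end{equation}
Again by (F2), polar coordinates at $q$ map these points into a plane sector of angle $\alpha$ without decreasing distances. The same holds at $-q$. Therefore
\begin{equation}\label{lunearea}
\Area(H\setminus H')\le\frac{\alpha L^2}{4\cos^2(\alpha/2)} .
\end{equation}

\subsection*{Step 4: a circle of hemispheres}
Let $\Theta$ be a countable dense subset of $(-\frac\pi2,\frac\pi2)$. Fix finitely many points of $\Theta$ and a tolerance, and draw one independent signed index for each point. By \eqref{circle}, the probability that each value $\phi$ is within the tolerance of its point stays bounded away from zero. The probability that all the differences $\rho-|\phi-\phi'|$ are within the tolerance tends to $1$. A diagonal argument now gives signed indices $(j_s,\eps_s)$ for $s\in\Theta$, depending on $m$, such that
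\[
\rho_{st}:=\frac\pi2-\eps_s\eps_tT_{j_sj_t}\to|s-t|\qquad(s,t\in\Theta).
\]

Identify $\partial B_m$ with $\Sigma$ by radial projection. Along a subsequence, each curve $c_{j_s}$ converges uniformly to an equator of $\Sigma$. Along a further subsequence, one of its hemispheres $H^s$ has the following property: every compact subset of $\inte H^s$ eventually lies in $\inte(\eps_sH_{j_s})$.

On $\partial B_m$, the curvature of $\inte(\eps_sH_{j_s})\setminus\eps_tH_{j_t}$ is at most
\[
\sum_l\omega_l\,\frac{1-\eps_s\eps_tS_{j_sl}S_{j_tl}}2=2\rho_{st}.
\]
By weak convergence and \eqref{lunecurv}, $\alpha(H^s,H^t)\le|s-t|$. Replacing $\eps_t$ by $-\eps_t$ gives the opposite inequality. Extend the family to $\Theta+\pi\mathbb Z$ by $H^{s+\pi}=-H^s$. Then
\begin{equation}\label{angles}
\alpha(H^s,H^t)=|s-t|\qquad\text{whenever }|s-t|\le\pi .
\end{equation}
All parameters below lie in $\Theta+\pi\mathbb Z$.

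\subsection*{Step 5: the equators have a common point}
Let $s<u<s+\pi$. For any subdivision $s=s_0<\dots<s_N=u$, the sets $H^{s_l}\setminus H^{s_{l+1}}$ cover $H^s\setminus H^u$. Refining the subdivision and using \eqref{lunearea}, we get
\[
\Area(H^s\setminus H^u)\le\tfrac14L^2(u-s).
\]
In the same way,
\[
\Area(H^s\cap H^u)=\Area(H^u\setminus H^{s+\pi})\le\tfrac14L^2(s+\pi-u).
\]
The two areas add up to $A/2=\frac14\pi L^2$, so both bounds are equalities.

Let $s<t<u$. The disjoint sets $H^s\setminus H^t$ and $H^t\setminus H^u$ cover $H^s\setminus H^u$, and their areas add up to its area. Hence $(H^s\cap H^u)\setminus H^t$ has area zero. The lune $H^s\cap H^u$ is the closure of its interior, so it is contained in $H^t$. Both its tips $\pm q$ then lie in $H^t\cap(-H^t)=\partial H^t$.

The same argument applies to $u<t<s+\pi$, with the same tips. So all the equators $\partial H^t$ pass through $q$ and $-q$.

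\subsection*{Step 6: conclusion}
Let $\gamma^t$ be the half of $\partial H^t$ that leaves $q$ with $H^t$ on its left. By \eqref{angles}, for $|s-t|\le\pi$ the shortest paths $\gamma^s$ and $\gamma^t$ make the angle $|s-t|$ at both $q$ and $-q$.

On the doubly covered disk of radius $L/2$, the meridians from one centre to the other have length $L$. Map the meridian of longitude $t$ onto $\gamma^t$ by arclength. By (F2), this map is $1$-Lipschitz on a dense subset of each sheet. The two continuous extensions agree on the rim, so they define a $1$-Lipschitz map $\Phi$ from the doubly covered disk to $\Sigma$.

The surface $\Sigma$ is covered by lunes bounded by the paths $\gamma^t$, with arbitrarily small angles. By \eqref{radius} and (F2), each point of a lune of small angle $\alpha$ is within $\alpha L$ of one of its sides. The image of $\Phi$ is thus dense and compact, so $\Phi$ is onto.

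Both surfaces have area $\frac\pi2L^2$. By Li's theorem \cite{Li}, a $1$-Lipschitz surjection between compact Alexandrov spaces of the same dimension and volume is an isometry if its domain has no boundary. So $\Phi$ is an isometry. This completes the proof of Theorem \ref{main}.\qed

\section{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{pu}]
By Alexandrov's realization theorem \cite{A}, the double cover is isometric to a closed convex surface $\Sigma$. Its curvature measure is absolutely continuous, so $\Sigma$ is not a doubly covered domain.

By Pogorelov's theorem \cite{Po}, every isometry between closed convex surfaces is induced by an isometry of $\R^3$. The deck transformation is thus an orthogonal involution about the centroid of the body. It fixes no line through the centroid, since such a line would meet $\Sigma$. So it is $x\mapsto-x$.

Now $\ell$ lifts to the function $d(x,-x)$, and Theorem \ref{main} gives $2\Area<\frac\pi2\max\ell^2$. Quotients of increasingly flat oblate spheroids show that the constant is optimal.
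\end{proof}

\begin{proof}[Proof of Corollary \ref{gen}]
Let $C=\frac12(B-B)$. The square root of surface area is concave under Minkowski addition \cite{Sc}, so $\Area(\partial C)\ge A$. By Theorem \ref{main}, there is $x\in\partial C$ with
\[
d_{\partial C}(x,-x)\ge\sqrt{2A/\pi}.
\]

(a) Every plane through $\pm x$ cuts $C$ in a domain of perimeter at least $2d_{\partial C}(x,-x)$. The projection of $C$ to this plane contains that domain. It has the same perimeter as the projection of $B$, because perimeter is additive under Minkowski addition in the plane. For optimality, take a circular cylinder of radius $1$ and height tending to $0$. Its area tends to $2\pi$, and every line lies in a plane parallel to the axis, on which the projection has perimeter tending to $4$.

(b) The body $C$ lies in a translate of $\frac{1+t}2B$. Nearest-point projection from the boundary of that translate to $\partial C$ is onto and does not increase lengths. Hence $d_{\partial C}(x,-x)\le\frac{1+t}2D$.
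\end{proof}

\end{document}
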